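# Wasserstein barycenters can be approximated in almost-linear time in fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In fixed dimension, a Wasserstein barycenter of $k$ distributions on $n$ points can be computed in polynomial time. However, the degree of this polynomial grows with the dimension, and the error of first-order methods scales with the squared diameter of the data. This paper shows that in any fixed dimension, a $(1+\varepsilon)$-approximate barycenter can be computed in $n^{1+o(1)}$ time, up to factors polynomial in $1/\varepsilon$ and the bit precision. The algorithm reads a small random sample of the input distributions and solves one minimum-cost flow problem for each. We also show that both restrictions are needed. In unrestricted dimension the optimal runtime is $n^{\Theta(1/\varepsilon)}$ under Gap-ETH. In dimension seven, high-precision computation is already as hard as general linear programming.

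## 1 Introduction

Let $\mu_1,\dots,\mu_k$ be probability distributions on $\mathbb R^d$ with at most $n$ atoms each, and let $\lambda_1,\dots,\lambda_k$ be positive weights with sum $1$. Write $\mathcal W$ for the squared $2$-Wasserstein distance. A *Wasserstein barycenter* [2] is a distribution attaining

$$\mathrm{OPT}=\min_\nu F(\nu),\qquad F(\nu)=\sum_{i=1}^k\lambda_i\,\mathcal W(\mu_i,\nu).$$

Barycenters are a standard way to average point clouds, images and posterior distributions. We call $\nu$ a *$(1+\varepsilon)$-approximate barycenter* if $F(\nu)\le(1+\varepsilon)\mathrm{OPT}$.

**Open problem: computing barycenters in almost-linear time.** Altschuler and Boix-Adserà [4] proved that barycenters are computable in polynomial time for fixed $d$, and they identified large inputs as the remaining challenge. Optimal transport between two distributions has an almost-linear-time approximation scheme in fixed dimension. Is averaging many distributions harder than comparing two? To our knowledge, no such scheme for barycenters was known even for three distributions in the plane. This paper gives one for every $k$ and every fixed $d$.

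**Key obstacle.** The function $F$ is convex, and its subgradients come from transport problems. However, its Lipschitz constant is of the order of the squared diameter $R$ of the data, and $R$ can be far larger than $\mathrm{OPT}$. For example, if each $\mu_i$ consists of $n$ random points in the unit square, then $\mathrm{OPT}=O((\log n)/n)$ in expectation [3]. An almost-linear algorithm must therefore work at the scale on which mass typically moves, while allowing small amounts of mass to move very far.

### 1.1 Prior work

**Exact algorithms.** The algorithm of [4] takes $(nk)^d$ times a polynomial in the input size. The problem is NP-hard when $d$ is part of the input [5]. For $k\ge3$, the standard LP is not a minimum-cost flow problem even when the support of $\nu$ is prescribed [19].

**Additive error.** Most algorithms fix a candidate support and run a first-order method; see, e.g., [14, 17, 18]. Their runtimes for additive error $\alpha$ are polynomial in $R/\alpha$. The closest to ours is the stochastic mirror descent method of Dvinskikh [17], which solves about $(R/\alpha)^2$ transport problems on random inputs. In the example above, this bound is at least about $n^2$ transport problems for constant relative error.

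**Relative error.** Borgwardt [10] and von Lindheim [20] gave $2$-approximations. Wang and Xie [26] obtained the ratio $1+1/r$ in $\tilde O(n^{r+3}k^3d)$ time in any dimension.

For the $1$-Wasserstein distance, Agarwal, Raghvendra, Shirzadian and Yao [1] gave a near-linear-time approximation scheme in fixed dimension. It starts from an approximation of the metric by trees, which is not available for squared distances; see [6] for obstructions. For a single $2$-Wasserstein distance, one can combine a sparse network of few hops with almost-linear-time flow algorithms [11, 13]; see, e.g., [7, §5].

### 1.2 Contribution

Below, $\log U$ denotes the bit precision of the input (see §2.1), and $0<\varepsilon\le1/2$.

**Theorem 1.1 (Almost-linear time in fixed dimension).** *Fix $d\ge2$. There is a randomized algorithm that outputs a distribution $\nu$ with $\mathbb E F(\nu)\le(1+\varepsilon)\mathrm{OPT}$ in time*

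$$\big(n/\varepsilon^{d+2}\big)^{1+o(1)}\cdot\operatorname{polylog}U .$$

*It reads only $O(\varepsilon^{-2}\log^2(U/\varepsilon))$ of the input distributions, drawn at random according to $\lambda$. The output has $O(n\varepsilon^{-d/2}\log U)$ atoms.*

By Markov's inequality, $\nu$ is $(1+3\varepsilon)$-approximate with probability at least $2/3$. The runtime depends on $k$ only through the precision of the weights, so for large $k$ it is sublinear in the input size $nk$. Near-optimal transport plans from $\nu$ to all the $\mu_i$ cost $k$ further flow computations, which is almost linear in $nk$.

The theorem fixes the dimension and has polynomial dependence on $1/\varepsilon$. The next two results explain these restrictions. The lower bounds apply to randomized algorithms that succeed with probability $2/3$.

**Theorem 1.2 (Unrestricted dimension).**

*(a) For every fixed integer $r\ge1$, one can compute $\nu$ with $\mathbb EF(\nu)\le(1+1/r+\varepsilon)\mathrm{OPT}$ in time $n^{r+1+o(1)}\operatorname{poly}(d,1/\varepsilon,\log U)$.*

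*(b) Assume Gap-ETH. There is $c>0$ such that, for every fixed $\varepsilon\le c$, no algorithm computes $(1+\varepsilon)$-approximate barycenters in time $n^{c/\varepsilon}\operatorname{poly}(d,\log U)$. This holds even for $k=O(1/\varepsilon)$ uniform distributions with equal weights.*

Part (a) speeds up the scheme of [26], using the same candidate points. Part (b) shows that the exponent of that scheme is optimal up to a constant factor.

**Theorem 1.3 (High precision).** *Let $a\ge1$. Suppose that $(1+\varepsilon)$-approximate barycenters of four distributions in $\mathbb R^7$ can be computed in time $n^a\operatorname{polylog}(U/\varepsilon)$. Consider any integer system $A\xi=b$ that has $m$ nonzero entries, each of magnitude $\operatorname{poly}(m)$, and that has a solution in the unit cube. Then a point $\xi$ of the cube with $\|A\xi-b\|_\infty\le\varepsilon$ can be found in time $m^a\operatorname{polylog}(m/\varepsilon)$.*

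Such systems express all linear programs with polynomially bounded data and solutions. An almost-linear version of the high-precision algorithm of [4] would therefore solve all of these in almost-linear time.

The algorithm behind Theorem 1.1 starts from one random input distribution and learns where each of its atoms should move. The possible moves are sorted by length, and the learning rate is adapted to each length. The main new ingredient is a stability inequality for $\mathcal W$ under changes to these moves (Lemma 3.5). Its error depends on the mean squared length of the moves, and the diameter enters only through the number of length scales.

Several ideas are borrowed. The outer loop is dual averaging with implicit updates [23]. The regularizer is a piecewise-linear relative of the multiscale entropies used in online algorithms [12]. The stability proof bounds a *conditional* expected displacement, as in Marton's transport inequality [22].

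## 2 Preliminaries

We fix notation in §2.1. We then recall the multimarginal formulation in §2.2 and the flow algorithms that we use in §2.3.

### 2.1 Notation

We write $[L]=\{1,\dots,L\}$ and $t_+=\max(t,0)$. In a metric space, $\mathcal W(\mu,\nu)$ is the minimum of $\mathbb E\operatorname{dist}(X,Y)^2$ over couplings of $\mu$ and $\nu$.

After scaling and translating, all atoms lie in $\{0,\dots,U\}^d$, where $U\ge2$. The weights are fractions with a common denominator at most $U$, and so are the masses of each $\mu_i$. An algorithm may draw $i\sim\lambda$ and read $\mu_i$. For nonuniform weights this takes one preliminary pass over $\lambda$, which we do not count. All runtimes are expected runtimes. Powers of two may have negative exponents.

We exclude the trivial case in which all the $\mu_i$ coincide. If $\mu_i\ne\mu_j$, then $\mathcal W(\mu_i,\mu_j)\ge U^{-2}$, so the triangle inequality gives

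$$\mathrm{OPT}\ge \frac{1}{2U}\,\mathcal W(\mu_i,\mu_j)\ge U^{-4}.\tag{2.1}$$

### 2.2 Multimarginal formulation

For points $x=(x_1,\dots,x_k)$, let $\bar x=\sum_i\lambda_ix_i$ and

$$C(x)=\sum_i\lambda_i\|x_i-\bar x\|^2=\sum_i\lambda_i\|x_i\|^2-\|\bar x\|^2=\sum_{i<j}\lambda_i\lambda_j\|x_i-x_j\|^2 .$$

For every $y$ we have

$$\sum_i\lambda_i\|x_i-y\|^2=C(x)+\|y-\bar x\|^2.\tag{2.2}$$

Combining this identity with the gluing of couplings gives the following standard fact [2].

**Lemma 2.1.** *$\mathrm{OPT}$ is the minimum of $\mathbb E\,C(X)$ over couplings $X=(X_1,\dots,X_k)$ of $\mu_1,\dots,\mu_k$. If $X$ is optimal and $Y\sim\nu$ is defined on the same probability space, then $F(\nu)\le\mathrm{OPT}+\mathbb E\|Y-\bar X\|^2$.*

### 2.3 Algorithms for minimum-cost flow

**Theorem 2.2 ([11, 13] and [8]).** *Consider a feasible minimum-cost flow problem with $m$ arcs, whose demands, capacities and costs are integers of magnitude at most $Q$. In time $m^{1+o(1)}\operatorname{polylog}Q$ one can find an optimal integer flow, together with integer potentials $\pi$ such that every residual arc $(u,v)$ has reduced cost $\operatorname{cost}(u,v)+\pi(v)-\pi(u)\ge0$.*

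The flow is computed by [11, 13]. The potentials come from one negative-weight shortest-path computation in the residual graph [8].

## 3 Algorithm

This section proves Theorems 1.1 and 1.2(a). There are two steps.

1. *Reduction to minimum-cost flow.* Given a list of possible moves for each atom of a reference distribution, we optimize over all ways of using these moves by solving a few flow problems. This step works in any metric space.
2. *Small flow problems in fixed dimension.* We show that short lists of moves and sparse networks suffice in $\mathbb R^d$.

Fix a metric space, a finitely supported *reference distribution* $\rho$, a number $s>0$, integers $L,N\ge1$, and a power of two $\eta\le1$. Set $s_0=0$ and $s_\ell=2^\ell s$ for $\ell\ge1$.

**Definition 3.1 (Menus and kernels).** A system of *menus* assigns to each atom $x$ of $\rho$ and each $\ell\in[L]$ a set $\mathcal Y_\ell(x)$ of at most $N$ points within distance $s_\ell$ of $x$. We put $\mathcal Y_0(x)=\{x\}$ and write $\mathcal Y$ for the union of all these sets.

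An *option* for $x$ is a pair $(\ell,y)$ with $y\in\mathcal Y_\ell(x)$, and $\ell$ is its *level*. A *kernel* $K$ assigns to each $x$ a probability distribution $K_x$ on its options. When $x\sim\rho$ and $(\ell,y)\sim K_x$, we write $\nu_K$ for the law of $y$, and $M(K)=\mathbb E\,s_\ell^2$.

The kernels form a convex set, and both $\nu_K$ and $M(K)$ are linear in $K$.

**Definition 3.2 (Networks).** A *network* for $\mu_i$ is an acyclic directed graph with nonnegative arc costs. It has a source for each $y\in\mathcal Y$ and a sink for each atom $z$ of $\mu_i$, and its shortest-path costs $c_i$ satisfy

$$\operatorname{dist}(y,z)^2\le c_i(y,z)\le(1+4\eta)\operatorname{dist}(y,z)^2+4\eta s^2.\tag{3.1}$$

The two steps are the following propositions.

**Proposition 3.3 (Step 1).** *Given menus and networks, there is an algorithm that runs for $T=O\big(\eta^{-2}L(L+\log(N/\eta))\big)$ rounds and outputs a distribution $\nu$ on $\mathcal Y$ such that every kernel $K^*$ satisfies*

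$$\mathbb EF(\nu)\le F(\nu_{K^*})+18\eta\,\big(F(\nu_{K^*})+M(K^*)+s^2\big).$$

*Each round draws $i\sim\lambda$ and solves one minimum-cost flow problem. Its graph consists of the network for $\mu_i$ and $O(|\operatorname{supp}\rho|\cdot NL\cdot\eta T)$ further arcs.*

**Proposition 3.4 (Step 2).** *Fix $d$, draw $i_0\sim\lambda$, and let $\rho=\mu_{i_0}$. There are menus with $s^2\le\mathrm{OPT}$, $L=O(\log U)$ and $N=O(\eta^{-d/2})$, and each $\mu_i$ has a network with $O(n\eta^{-d}L^2)$ arcs. Each of these objects can be built in time linear in its size, up to a factor $\operatorname{polylog}(U/\eta)$. Moreover, there is a kernel $K^*$, depending on $i_0$, with*

$$\mathbb EF(\nu_{K^*})\le(1+5\eta)\mathrm{OPT},\qquad \mathbb EM(K^*)\le20\,\mathrm{OPT}.$$

### 3.1 Step 1: reduction to minimum-cost flow

**The regularizer.** For each atom $x$ and each $\ell\in[L]$ we monitor two kinds of events concerning a random option for $x$:

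- the *tail* event that its level is at least $\ell$;
- for each $y\in\mathcal Y_\ell(x)$, the *singleton* event that it equals $(\ell,y)$.

For a monitored event $e$ attached to $(x,\ell)$, let $u_e(K)=K_x(e)$ and $w_e=\rho(x)s_\ell^2$. An option of level $\ell\ge1$ lies in one singleton event and in the tail events of levels $1,\dots,\ell$. Summing geometric series gives

$$\sum_ew_eu_e(K)\le3M(K),\qquad \sum_ew_e\le3N4^Ls^2.\tag{3.2}$$

Let $\gamma$ be the largest power of two with $\gamma\le\eta/(304L)$. Let $\delta$ be the largest power of two with $\delta\le\gamma\eta/(N4^L)$. Define

$$\mathcal B=\big\{\,i\gamma2^{-j},\ 1-i\gamma2^{-j}\ :\ i,j\in\mathbb Z,\ \ 0\le i\le1/\gamma,\ \ \delta\le2^{-j}\le1\,\big\},$$

$$\varphi(u)=\sum_{b\in\mathcal B}(u-b)_+,\qquad H(K)=\sum_ew_e\,\varphi(u_e(K)).$$

The breakpoints $\mathcal B$ become geometrically denser near $0$ and $1$. Thus, up to scaling and a linear term, $\varphi$ imitates $u\log u+(1-u)\log(1-u)$. We have

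$$|\mathcal B|=O\big(\eta^{-1}L(L+\log(N/\eta))\big),\qquad 0\le H\le3|\mathcal B|\,M.\tag{3.3}$$

The convexity of $H$ is measured by

$$\Gamma(K,K')=H(K)+H(K')-2H\big(\tfrac{K+K'}2\big)\ge0.$$

The key lemma says that $\Gamma$ controls the change in transport cost to any target.

**Lemma 3.5 (Stability).** *For every finitely supported $\mu$ and all kernels $K,K'$,*

$$\mathcal W(\mu,\nu_K)\le(1+\eta)\mathcal W(\mu,\nu_{K'})+\Gamma(K,K')+3\eta\big(M(K)+M(K')\big)+\eta s^2.$$

We prove it at the end of this subsection.

**The iteration.** For a distribution $\nu$ on $\mathcal Y$, let $W_i(\nu)$ be the optimal cost of transporting $\nu$ to $\mu_i$ under the costs $c_i$. The algorithm builds affine functions $a_t(\nu)=\langle g_t,\nu\rangle+\text{const}$ and maintains a minimizer $K_t$ of

$$\Phi_t(K)=H(K)+6\eta t\,M(K)+\sum_{\tau=1}^ta_\tau(\nu_K).$$

It proceeds as follows, with $T=|\mathcal B|/\eta$.

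1. Let $K_0$ be the kernel that always chooses level $0$. It minimizes $\Phi_0$, and $\Phi_0(K_0)=M(K_0)=0$.
2. For $t=1,\dots,T$, draw $i_t\sim\lambda$ independently, and compute $K_t$ and $a_t$ by Lemma 3.6 below.
3. Output $\nu_{K_t}$ for a uniformly random $t\in\{0,\dots,T-1\}$.

**Lemma 3.6 (One round).** *Given $a_1,\dots,a_{t-1}$ and $i_t$, one minimum-cost flow computation yields $K_t$ and $a_t$ such that:*

*(i) $a_t\le W_{i_t}$ on all distributions on $\mathcal Y$, with equality at $\nu_{K_t}$;*

*(ii) $K_t$ minimizes $\Phi_t$;*

*(iii) $0\le g_t\le\max c_{i_t}$.*

*Proof.* The graph has two parts. In the first part, each atom $x$ has a path $(x,0)\to(x,1)\to\dots\to(x,L)$, with supply $\rho(x)$ at $(x,0)$. There is also an arc from $(x,\ell)$ to each $y\in\mathcal Y_\ell(x)$. Flows in this part correspond to kernels. Each monitored event $e$ corresponds to an arc, which carries $\rho(x)u_e$ units: tail events correspond to path arcs, and singleton events to arcs entering $\mathcal Y$.

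Replace the arc of an event $e$ attached to $(x,\ell)$ by parallel arcs, one for each interval between consecutive points of $\mathcal B$. The $j$-th of these has cost $js_\ell^2$, and its capacity is $\rho(x)$ times the length of the $j$-th interval. The cheapest way to send $\rho(x)u_e$ units then costs $w_e\varphi(u_e)$. Finally, add $6\eta ts_\ell^2+\sum_{\tau<t}g_\tau(y)$ to the cost of every arc from $(x,\ell)$ to $y$. Up to a constant, the kernel $K$ now costs $\Phi_{t-1}(K)+6\eta M(K)$.

The second part is the network for $\mu_{i_t}$, with demand $\mu_{i_t}(z)$ at each sink $z$. Its arcs have capacity $2$, so they are never saturated.

Compute an optimal flow and potentials $\pi$, normalized so that the minimum of $\pi$ over the sinks is $0$. Let $K_t$ be the kernel of this flow, and set

$$\hat a(\nu)=\sum_y\pi(y)\nu(y)-\sum_z\pi(z)\mu_{i_t}(z).$$

In the second part all reduced costs are nonnegative, and they vanish on arcs that carry flow. Hence $\pi(y)-\pi(z)\le c_{i_t}(y,z)$, with equality along flow paths. This is (i) for $\hat a$.

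In the first part, the flow saturates the arcs of negative reduced cost and avoids those of positive reduced cost. It therefore minimizes the total reduced cost there. Up to a constant, the least total reduced cost of a flow representing $K$ is $\Phi_{t-1}(K)+6\eta M(K)+\hat a(\nu_K)$. This is (ii) for $\hat a$.

Define $a_t$ by replacing each $\pi(y)$ in $\hat a$ by $g_t(y)=\pi(y)_+$. The inequalities $g_t(y)-\pi(z)\le c_{i_t}(y,z)$ persist because $\pi(z)\ge0$. They give the bound in (i), and taking a sink with $\pi(z)=0$ gives (iii). Every atom $y$ of $\nu_{K_t}$ starts a flow path, so it has $\pi(y)\ge0$. Thus $a_t\ge\hat a$ with equality at $\nu_{K_t}$, which preserves (ii) and the equality in (i). ∎

*Proof of Proposition 3.3.* The bounds on the numbers of rounds and arcs follow from (3.3) and the construction above. Write $\nu_t=\nu_{K_t}$ and $\Gamma_t=\Gamma(K_{t-1},K_t)$. The kernel $K_{t-1}$ minimizes $\Phi_{t-1}$, and $\Phi_{t-1}-H$ is affine. Therefore

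$$\Phi_{t-1}(K_t)-\Phi_{t-1}(K_{t-1})\ \ge\ \Phi_{t-1}(K_t)+\Phi_{t-1}(K_{t-1})-2\Phi_{t-1}\big(\tfrac{K_t+K_{t-1}}2\big)=\Gamma_t.$$

By Lemma 3.6(i) and (3.1), we also have $a_t(\nu_t)\ge\mathcal W(\mu_{i_t},\nu_t)$. Telescoping gives

$$\Phi_T(K_T)\ge\sum_{t=1}^T\Big[\Gamma_t+6\eta M(K_t)+\mathcal W(\mu_{i_t},\nu_t)\Big].$$

Apply Lemma 3.5 with $\mu=\mu_{i_t}$, $K=K_{t-1}$ and $K'=K_t$, and sum over $t$. Since $M(K_0)=0$ and $K_T$ minimizes $\Phi_T$, we obtain

$$\sum_{t=1}^T\mathcal W(\mu_{i_t},\nu_{t-1})\le(1+\eta)\Phi_T(K_T)+\eta Ts^2\le(1+\eta)\Phi_T(K^*)+\eta Ts^2.$$

The index $i_t$ is independent of $\nu_{t-1}$, so the left side has expectation $T\cdot\mathbb EF(\nu)$. On the right, (3.3), Lemma 3.6(i) and (3.1) give

$$\mathbb E\,\Phi_T(K^*)\le T\big[9\eta M(K^*)+(1+4\eta)F(\nu_{K^*})+4\eta s^2\big].$$

Divide by $T$ and use $\eta\le1$. ∎

It remains to prove Lemma 3.5. For $u,u'\in[0,1]$ define

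$$h(u,u')=\min\big\{\max(u,u'),\ \max(1-u,1-u')\big\},\qquad \chi(u,u')=\frac{(u-u')^2}{h(u,u')},$$

with $\chi(u,u)=0$. We first bound the change in transport cost in terms of $\chi$, and then compare $\chi$ with $\Gamma$.

**Lemma 3.7.** *Write $u_e=u_e(K)$ and $u'_e=u_e(K')$. Then*

$$\mathcal W(\mu,\nu_K)\le(1+\eta)\mathcal W(\mu,\nu_{K'})+\sum_ew_e\Big[\frac{10L}\eta\chi(u_e,u_e')+5|u_e-u_e'|\Big].$$

*Proof.* Fix an atom $x$. We couple $K_x$ and $K'_x$ one level at a time.

Let $S_\ell$ be the $K_x$-probability that the level is at most $\ell$. For $\ell\in[L]$, put $P_\ell(b)=K_x(b)$ for each option $b$ of level $\ell$, and put $P_\ell(\bot)=S_{\ell-1}$ for an extra symbol $\bot$. Draw independent variables $A_\ell$ with laws $P_\ell/S_\ell$, using an arbitrary law if $S_\ell=0$. Let $A=A_\ell$ for the largest $\ell$ with $A_\ell\ne\bot$, and let $A=(0,x)$ if there is no such $\ell$. By downward induction, the probability that $A_j=\bot$ for all $j>\ell$ is $S_\ell$. Hence $A\sim K_x$.

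Define primed objects in the same way from $K'_x$. Couple each pair $(A_\ell,A'_\ell)$ maximally, independently over $\ell$. Let $I_\ell$ be the indicator that $A'$ has level at most $\ell$ and $A_\ell\ne A'_\ell$. Let $D$ be the distance between the points chosen by $A$ and $A'$.

If all $I_\ell$ vanish, then $A=A'$. Otherwise, both $A$ and $A'$ have level at most the largest $\ell$ with $I_\ell=1$. Hence

$$D\le2\max_\ell s_\ell I_\ell.\tag{3.4}$$

Let $p_\ell=\mathbb E[I_\ell\mid A']$, and write $\alpha(a,a')=|a-a'|/\max(a,a')$, with $\alpha(0,0)=0$. Conditioning on $A'$ amounts to fixing $A'_j$ for all $j$ at or above the level of $A'$. If that level exceeds $\ell$, then $p_\ell=0$. Otherwise, with $b=A'_\ell$,

$$p_\ell=\Big(1-\frac{P_\ell(b)}{P'_\ell(b)}\cdot\frac{S'_\ell}{S_\ell}\Big)_+\le\alpha\big(P_\ell(b),P'_\ell(b)\big)+\alpha(S_\ell,S'_\ell).$$

Here we used $1-vv'\le(1-v)_++(1-v')_+$ for $v,v'\ge0$. If $S_\ell=0$, the upper bound on $p_\ell$ still holds, because its last term equals $1$. The event that $A'$ has level at most $\ell$ and $A'_\ell=b$ has probability $P'_\ell(b)$. So for $q\in\{1,2\}$,

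$$\mathbb E\,p_\ell^{\,q}\le2^{q-1}\Big[\sum_bP'_\ell(b)\,\alpha\big(P_\ell(b),P'_\ell(b)\big)^q+S'_\ell\,\alpha(S_\ell,S'_\ell)^q\Big].$$

Each term in the bracket has the form $a'\alpha(a,a')^q$, where $(a,a')$ is $(u_e,u'_e)$ or $(1-u_e,1-u'_e)$ for a monitored event $e$. Such a term is at most $|u_e-u'_e|$ for $q=1$, and at most $\chi(u_e,u'_e)$ for $q=2$. The events that occur are those of level $\ell$, once each, and the tail event of level $\ell+1$. (For $\ell=L$ the last term is zero.)

Now let $x\sim\rho$ be random. Since $s_\ell^2=s_{\ell+1}^2/4$, we get

$$\sum_\ell s_\ell^2\,\mathbb Ep_\ell\le\frac54\sum_ew_e|u_e-u'_e|,\qquad \sum_\ell s_\ell^2\,\mathbb Ep_\ell^2\le\frac52\sum_ew_e\,\chi(u_e,u'_e).$$

Put $\bar D=\mathbb E[D\mid x,A']$. By (3.4), we have $D^2\le4\sum_\ell s_\ell^2I_\ell$ and $\bar D\le2\sum_\ell s_\ell p_\ell$. Applying Cauchy–Schwarz to the second bound, we conclude that

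$$\mathbb ED^2\le5\sum_ew_e|u_e-u'_e|,\qquad \mathbb E\bar D^2\le10L\sum_ew_e\,\chi(u_e,u'_e).\tag{3.5}$$

Finally, couple $Z\sim\mu$ optimally with the point chosen by $A'$, in such a way that $Z$ and $A$ are conditionally independent given $(x,A')$. Let $D_0$ be the distance from $Z$ to that point, so that $\mathbb ED_0^2=\mathcal W(\mu,\nu_{K'})$. The triangle inequality and conditional independence give

$$\mathcal W(\mu,\nu_K)\le\mathbb E(D_0+D)^2=\mathbb ED_0^2+2\,\mathbb E[D_0\bar D]+\mathbb ED^2\le(1+\eta)\mathbb ED_0^2+\frac{\mathbb E\bar D^2}\eta+\mathbb ED^2.$$

Substituting (3.5) finishes the proof. ∎

*Proof of Lemma 3.5.* Fix $u,u'\in[0,1]$, and abbreviate $\Delta=|u-u'|$, $h=h(u,u')$ and $\chi=\chi(u,u')$. Note that $\chi\le h\le u+u'$. From the definition of $\varphi$,

$$G:=\varphi(u)+\varphi(u')-2\varphi\big(\tfrac{u+u'}2\big)=\sum_{b\in\mathcal B\text{ between }u\text{ and }u'}\min\big(|b-u|,|b-u'|\big).$$

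We claim that

$$\frac{\chi}{16\gamma}-\frac\Delta4\le G+\frac{\delta}{16\gamma}.\tag{3.6}$$

This is clear if $h<\delta$. Otherwise, since $\mathcal B$ is symmetric about $1/2$, we may assume that $h=\max(u,u')$. Choose $j$ with $h\le2^{-j}<2h$. Then $\mathcal B$ contains all multiples of $\gamma2^{-j}$ in $[0,h]$. At least $\Delta/(4\gamma h)-1$ of them lie in the middle half of the interval between $u$ and $u'$, and each of these contributes at least $\Delta/4$ to $G$. This proves (3.6).

Next, $6\Delta=6\sqrt{h\chi}\le\eta h+9\chi/\eta$, and $19L/\eta\le1/(16\gamma)$ by the choice of $\gamma$. Hence

$$\frac{10L}\eta\chi+5\Delta\ \le\ \frac{19L}\eta\chi-\frac\Delta4+\eta h\ \le\ G+\eta(u+u')+\frac\delta{16\gamma}.$$

Apply this to each pair $(u_e,u'_e)$, multiply by $w_e$, and sum over $e$. By (3.2) and the choice of $\delta$, the right side sums to at most $\Gamma(K,K')+3\eta(M(K)+M(K'))+\eta s^2$. Now apply Lemma 3.7. ∎

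### 3.2 Step 2: small flow problems in fixed dimension

The menus and the networks both come from one family of grids.

*Proof of Proposition 3.4.* Let $s$ be the largest power of two with $s\le U^{-2}$. Then $s^2\le\mathrm{OPT}$ by (2.1). Let $L$ be the least integer with $s_L\ge2\sqrt d\,U$, and let $\kappa$ be the largest power of two with $\kappa^2d\le\eta$.

Define the grid $\mathcal G_\ell=\kappa s_\ell\mathbb Z^d$. Every point of $\mathbb R^d$ is within $\sqrt\eta\,s_\ell/2$ of $\mathcal G_\ell$. For $v\in\mathbb R^d$, let $\mathcal G_\ell(v)$ be the set of points of $\mathcal G_\ell$ within distance $s_\ell$ of $v$. This set has at most $(2/\kappa+1)^d=O(\eta^{-d/2})$ elements. The menus are $\mathcal Y_\ell(x)=\mathcal G_\ell(x)$.

*The kernel.* Let $X$ be an optimal coupling as in Lemma 2.1, independent of $i_0$. Then $\mathbb E\|X_{i_0}-\bar X\|^2=\mathrm{OPT}$. Let $\ell\ge1$ be the least level with $\|X_{i_0}-\bar X\|\le s_\ell/2$, and note that $\ell\le L$. Let $Y$ be a point of $\mathcal G_\ell$ nearest to $\bar X$. Then $(\ell,Y)$ is an option for $X_{i_0}$. Define $K^*_x$ as the conditional law of this option given $i_0$ and $X_{i_0}=x$.

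Minimality of $\ell$ gives $s_\ell^2\le16\|X_{i_0}-\bar X\|^2+4s^2$, so $\mathbb EM(K^*)\le20\,\mathrm{OPT}$. By Lemma 2.1,

$$\mathbb EF(\nu_{K^*})\le\mathrm{OPT}+\tfrac\eta4\,\mathbb Es_\ell^2\le(1+5\eta)\mathrm{OPT}.$$

*The networks.* The network for $\mu_i$ has three layers: the set $\mathcal Y$, a layer of grid points, and the atoms of $\mu_i$. For each $\ell\in[L+1]$, join every $y\in\mathcal Y$ to every $v\in\mathcal G_\ell(y)$ at cost $2\|y-v\|^2$. Likewise, for every atom $z$, join every $v\in\mathcal G_\ell(z)$ to $z$ at cost $2\|v-z\|^2$. Since $|\mathcal Y|=O(nLN)$, there are $O(nL^2N^2)$ arcs. Repeated grid points are identified by sorting.

A path $y\to v\to z$ costs

$$\|y-z\|^2+4\big\|v-\tfrac{y+z}2\big\|^2,$$

which gives the lower bound in (3.1). For the upper bound, take the least $\ell\ge1$ with $\|y-z\|\le s_\ell$. We have $\ell\le L+1$, because $\|y-z\|\le s_L+\sqrt d\,U$. A point of $\mathcal G_\ell$ nearest to the midpoint $(y+z)/2$ lies in both $\mathcal G_\ell(y)$ and $\mathcal G_\ell(z)$. The cost of the path through it exceeds $\|y-z\|^2$ by at most $\eta s_\ell^2\le4\eta(\|y-z\|^2+s^2)$. ∎

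### 3.3 Combining the two steps

*Proof of Theorem 1.1.* Let $\eta$ be the largest power of two with $\eta\le\varepsilon/500$. Apply Proposition 3.3, conditionally on $i_0$, to the menus and networks of Proposition 3.4. This gives

$$\mathbb EF(\nu)\le(1+5\eta)\mathrm{OPT}+18\eta\,(6+20+1)\,\mathrm{OPT}\le(1+\varepsilon)\mathrm{OPT}.$$

The output is supported on $\mathcal Y$, which has $O(n\varepsilon^{-d/2}\log U)$ points. There are $T=O(\varepsilon^{-2}\log^2(U/\varepsilon))$ rounds. Each flow problem has $n(\varepsilon^{-d}+\varepsilon^{-d/2-1})\operatorname{polylog}(U/\varepsilon)$ arcs, and the first term dominates because $d\ge2$.

It remains to check the sizes of the numbers. In round $t$, the capacities and demands have a common denominator at most $U^2/(\gamma\delta)$. All costs are integer multiples of $\eta\kappa^2s^2$. This follows by induction on $t$, because Theorem 2.2 returns integer potentials for integer costs. By Lemma 3.6(iii), the costs grow at most linearly in $t$. After scaling, all data are therefore integers of size $\operatorname{poly}(U/\varepsilon)$, and Theorem 2.2 gives the stated runtime. ∎

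To obtain transport plans, route $\nu$ to each $\mu_i$ through its network and decompose the flow into two-arc paths. By (3.1), these plans have total weighted cost at most $(1+8\eta)F(\nu)$.

*Proof of Theorem 1.2(a).* Keep $\rho=\mu_{i_0}$, $s$, $L$ and $\eta$ as above. Following [26], draw $j_1,\dots,j_r\sim\lambda$ independently, and form all averages $(z_1+\dots+z_r)/r$ in which each $z_a$ is an atom of $\mu_{j_a}$. Let $\mathcal Y_\ell(x)$ consist of the averages within distance $s_\ell$ of $x$, so that $N\le n^r$. Use complete bipartite networks with exact costs.

Let $X$ be an optimal coupling, independent of all the indices, and let $Y=(X_{j_1}+\dots+X_{j_r})/r$. Given $X$, the points $X_{i_0},X_{j_1},\dots,X_{j_r}$ are independent with mean $\bar X$ and variance $C(X)$. Hence

$$\mathbb E\|Y-\bar X\|^2=\mathrm{OPT}/r,\qquad \mathbb E\|X_{i_0}-Y\|^2\le2\,\mathrm{OPT}.$$

Assign to $Y$ the least level $\ell\ge1$ with $\|X_{i_0}-Y\|\le s_\ell$, and define $K^*$ by conditioning on the indices and on $X_{i_0}$. Then $\mathbb EF(\nu_{K^*})\le(1+1/r)\mathrm{OPT}$ and $\mathbb EM(K^*)\le12\,\mathrm{OPT}$. Proposition 3.3 gives the ratio $1+1/r+270\eta$.

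The number of rounds and the bit lengths are polynomial in $1/\varepsilon$ and $\log(dU)$. Each flow problem has $n^{r+1}$ arcs, up to a factor of the same kind. ∎

## 4 Lower bounds

Both reductions use the multimarginal formulation in Lemma 2.1.

### 4.1 Unrestricted dimension

Gap-ETH [16, 21] asserts that, for some $\beta>0$, no randomized algorithm running in time $O(2^{\beta m})$ distinguishes satisfiable $3$-CNF formulas with $m$ clauses from those in which every assignment violates at least $\beta m$ clauses. We combine it with the linear-size reduction to Max-Cut [24]. After decreasing $\beta$, it follows that no such algorithm estimates the maximum cut of an $m$-edge multigraph to within $\beta m$.

The difficulty is to write down the marginals of an optimal coupling without knowing an optimal cut. We split the cut into two random shares, each of which is uniform on its own. Secret sharing plays a similar role in the hardness of quantum marginal problems [9].

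*Proof of Theorem 1.2(b).* Take a multigraph with $m$ edges, no loops and no isolated vertices. Let $q=\lfloor\beta/(17\varepsilon)\rfloor$, and split the edges into nonempty groups $E_1,\dots,E_q$ of size at most $\lceil m/q\rceil$. Let $V_j$ be the set of endpoints of $E_j$, and let $\deg_j(v)$ be the degree of $v$ in $E_j$. Choose powers of two $\omega_v$ with $2\le\omega_v^2\deg(v)<8$.

Take orthonormal vectors $e_v^+,e_v^-$ for the vertices and $e_f$ for the edges, so that $d\le5m$. For $j\in[q]$, a sign $\sigma$, and $a\in\{\pm1\}^{V_j}$, define

$$x_{j,\sigma}(a)=\sum_{v\in V_j}\omega_v\deg_j(v)\,a_v\,e_v^\sigma+\sigma\sum_{f=uv\in E_j}a_ua_v\,e_f.$$

Let $\mu_{j,\sigma}$ be uniform on these points. Give the $k=2q$ distributions equal weights. The norms of the atoms do not depend on $a$, and $\Xi=\sum_{j,\sigma}\|x_{j,\sigma}\|^2$ is at most $34m$. Put $\Xi'=2\sum_v\omega_v^2\deg(v)^2$. We claim that

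$$\mathrm{OPT}=\frac\Xi k-\frac{\Xi'+4\operatorname{maxcut}}{k^2}.\tag{4.1}$$

Since $C=\Xi/k-\|\sum x_{j,\sigma}\|^2/k^2$, we must show that the largest value of $\mathbb E\|\sum x_{j,\sigma}\|^2$ over couplings is $\Xi'+4\operatorname{maxcut}$.

For the upper bound, consider any tuple of atoms, indexed by $(a^{j,\sigma})$. For each $(v,\sigma)$, let $\bar a_v^\sigma$ be a majority value of the $a_v^{j,\sigma}$, with weights $\deg_j(v)$. Let $t_v^\sigma\le\deg(v)/2$ be the weight of the minority. The coordinate $e_v^\sigma$ contributes

$$\omega_v^2\big(\deg(v)-2t_v^\sigma\big)^2\le\omega_v^2\deg(v)^2-4t_v^\sigma$$

to the squared norm. Each edge coordinate contributes $0$ or $4$. At most $\sum_{v,\sigma}t_v^\sigma$ edges involve a minority value. Any other edge contributes $4$ exactly when it is cut by the assignment $v\mapsto\bar a_v^+\bar a_v^-$. So the squared norm is at most $\Xi'+4\operatorname{maxcut}$.

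For the lower bound, let $a^*$ be the sign vector of a maximum cut, and let $a$ be a uniformly random sign vector on all the vertices. Set $a^{j,+}_v=a_v$ and $a^{j,-}_v=a_va^*_v$. This is a coupling of the $\mu_{j,\sigma}$, and it always attains the bound. This proves (4.1).

By (4.1), the value $F(\nu)$ of a $(1+\varepsilon)$-approximate barycenter determines the maximum cut to within

$$\varepsilon\cdot\frac{34m}k\cdot\frac{k^2}4=17\varepsilon qm\le\beta m.$$

This value can be computed in time polynomial in the sizes of the instance and of $\nu$. We have $n\le4^{\lceil m/q\rceil}=2^{O(\varepsilon m/\beta)}$, and $\log U=O(m)$ after scaling. For $\varepsilon\le c$, a runtime of $n^{c/\varepsilon}\operatorname{poly}(d,\log U)$ would therefore estimate the maximum cut in time $2^{O(cm/\beta)}\operatorname{poly}(m)$. For small $c$ this contradicts Gap-ETH. ∎

### 4.2 High precision

We first put the linear system in a normal form, in the manner of [25, 15]. We then realize this form geometrically, using the classical fact that the moment curve is neighborly.

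**Lemma 4.1.** *In time $m\operatorname{polylog}m$, a system as in Theorem 1.3 can be converted into a feasible system*

$$\sum_{j\in S}\zeta_j=b_S\quad\text{for all }S\in\mathcal P_1\cup\mathcal P_2\cup\mathcal P_3,\qquad\zeta\in[0,1]^p.\tag{4.2}$$

*Here $p=O(m\log^2m)$, each $\mathcal P_i$ is a partition of $[p]$ into blocks of size at most $3$, and $b_S\in\{0,\dots,|S|\}$. Any $\zeta\ge0$ that satisfies the equations to within $\theta$ yields a point $\xi$ of the unit cube with $\|A\xi-b\|_\infty\le\operatorname{poly}(m)\,\theta$.*

*Proof.* Call an equation *simple* if it says that a sum of at most three variables in $[0,1]$, with repetitions allowed, equals $1$. Simple equations define the constant $1$ and the complement $\bar x=1-x$ of a variable. They also express equality ($x+\bar y=1$), halving ($y+y+\bar x=1$), and addition when the sum is at most $1$ ($x+y+\bar z=1$).

Rearrange each row of $A\xi=b$ so that both sides have nonnegative coefficients. Divide by the least power of two that exceeds the sum of these coefficients, and expand the coefficients in binary. Each side becomes a formula of halvings and additions with values in $[0,1]$. This gives $O(m\log^2m)$ simple equations. Errors at most add up along a formula, so they grow by a factor $\operatorname{poly}(m)$ overall.

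Now create two variables $o$ and $\bar o$ for each occurrence of a variable in a simple equation. The partitions are as follows.

- For each simple equation, $\mathcal P_1$ contains the block $S$ of its occurrences, with right side $1$, and the block of their partners, with right side $|S|-1$.
- $\mathcal P_2$ consists of the blocks $\{o,\bar o\}$, with right side $1$.
- $\mathcal P_3$ consists of the blocks $\{\bar o,o^+\}$, with right side $1$, where $o^+$ is the cyclically next occurrence of the same variable.

The last two partitions force all copies of a variable to agree, so the new system is equivalent to the simple one. If its equations hold to within $\theta$, then the copies agree to within $p\theta$ and are at most $1+\theta$. Take one copy of each original variable and truncate it at $1$. ∎

*Proof of Theorem 1.3.* Start from (4.2), and let $\psi(t)=(t,t^2,\dots,t^6)$. For each block $S$, define $v_S\in\mathbb Z^6$ by

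$$q_S(t):=\prod_{j\in S}(t-j)^2=q_S(0)-\langle v_S,\psi(t)\rangle.$$

Distinct blocks have distinct vectors, because every $q_S$ has minimum $0$. Put $\Lambda=12\max_S\|v_S\|^2$.

Let $\mu_0$ be uniform on the points $(\Lambda\psi(j),0)\in\mathbb R^7$, for $j\in[p]$. For $i=1,2,3$ and each $S\in\mathcal P_i$, let $\mu_i$ have mass $b_S/p$ at $(v_S,1)$ and mass $(|S|-b_S)/p$ at $(v_S,0)$. Use equal weights. This instance has $n=O(p)$, and both $U$ and $\mathrm{OPT}$ are at most $\operatorname{poly}(m)$.

A tuple of atoms is described by an index $j$, blocks $S_1,S_2,S_3$, and last coordinates $\sigma_1,\sigma_2,\sigma_3$. Call it *good* if $j\in S_1\cap S_2\cap S_3$ and $\sigma_1=\sigma_2=\sigma_3$. A good tuple is determined by the pair $(j,\sigma_1)$.

Let $Q=\sum_{i<i'}\|v_{S_i}-v_{S_{i'}}\|^2$, which lies in $[0,\Lambda]$, and let $Q_j$ be its value on the three blocks containing $j$. Expanding the squares shows that $16\,C$ is a sum of terms that each depend on a single atom, plus

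$$Z=2\Lambda\sum_{i=1}^3q_{S_i}(j)+Q-Q_j+\sum_{i<i'}(\sigma_i-\sigma_{i'})^2.$$

We have $Z=0$ on good tuples and $Z\ge1$ on all others. The single-atom terms have the same expectation under every coupling. A solution $\zeta$ of (4.2) gives a coupling supported on good tuples, with mass $\zeta_j/p$ on $(j,1)$ and mass $(1-\zeta_j)/p$ on $(j,0)$. Consequently, every coupling satisfies $\mathbb E\,C=\mathrm{OPT}+\mathbb EZ/16$.

Let $\nu$ be a $(1+\varepsilon')$-approximate barycenter. Glue optimal couplings of $Y\sim\nu$ with $X_i\sim\mu_i$. By (2.2),

$$\mathbb EZ/16+\mathbb E\|Y-\bar X\|^2\le\varepsilon'\,\mathrm{OPT}.$$

So, outside an event of probability at most $16\varepsilon'\mathrm{OPT}$, the tuple is good and $\|Y-\bar X\|\le1/4$.

Let $y_{j,\sigma}$ be the mean of the good tuple $(j,\sigma)$. These points are at mutual distance at least $3/4$. Indeed, for equal $j$ their last coordinates differ by $3/4$. For distinct $j$ their first coordinates differ by at least $(\Lambda-6\max_S\|v_S\|)/4\ge3/2$. The closed balls $B_{j,\sigma}$ of radius $1/4$ around these points are therefore disjoint.

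Outside the exceptional event, for each $S\in\mathcal P_i$ we have $X_i=(v_S,1)$ exactly when $Y\in\bigcup_{j\in S}B_{j,1}$. Hence the numbers $\zeta_j=p\,\nu(B_{j,1})$ satisfy the equations (4.2) to within $16p\,\varepsilon'\mathrm{OPT}$. They can be computed by locating each atom of $\nu$ with a binary search on its first coordinate. Take $\varepsilon'=\varepsilon/\operatorname{poly}(m)$ and apply Lemma 4.1. ∎

## 5 Discussion

In fixed dimension, approximating the barycenter of any number of distributions costs little more than approximating a single Wasserstein distance. The subpolynomial factor in Theorem 1.1 comes only from the flow solver, so any faster solver improves the theorem directly. Step 1 uses only the triangle inequality. It therefore also applies to the costs $\operatorname{dist}^p$ with $1\le p\le2$, since $\operatorname{dist}^{p/2}$ is a metric.

Our results are theoretical. We have not implemented the algorithm, and its constants are large. Two questions remain: the optimal power of $1/\varepsilon$ in the runtime, and whether Theorem 1.3 holds in dimensions two and three.

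### 5.1 The number of distributions read

The factor $\varepsilon^{-2}$ in the number of rounds is optimal among algorithms that see $\lambda$ only through samples, as ours does.

**Proposition 5.1.** *Any such algorithm that outputs a $(1+\varepsilon)$-approximate barycenter with probability $2/3$ needs $\Omega(\varepsilon^{-2})$ samples, even for $d=2$, $n=2$ and $k=4$.*

*Proof.* Let $u_1,\dots,u_4$ be $(1,0),(1,1),(0,1),(-1,1)$, and let $\mu_i$ be uniform on $\{\pm u_i\}$. The maximum of $\|\sum_i\pm u_i\|^2$ is $10$. By Lemma 2.1, the objective $F_0$ with equal weights has minimum $7/8$, attained by the uniform distribution $\nu_0$ on $\{\pm(1,3)/4\}$. A direct computation gives $\mathcal W(\mu_1,\nu_0)-\mathcal W(\mu_3,\nu_0)=1$.

For $\varepsilon\le1/8$, let $F_\pm$ be the objective with weights $(\frac14\mp\varepsilon,\frac14,\frac14\pm\varepsilon,\frac14)$. Evaluating at $\nu_0$ and at its rotation by a right angle shows that both minima are at most $7/8-\varepsilon$. So a $(1+\varepsilon)$-approximate barycenter for $F_\pm$ has $F_\pm<7/8$.

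Since $F_++F_-=2F_0\ge7/4$, no distribution is $(1+\varepsilon)$-approximate for both objectives. The algorithm must therefore distinguish the two weight vectors. Their Kullback–Leibler divergence is $O(\varepsilon^2)$, so this takes $\Omega(\varepsilon^{-2})$ samples by Pinsker's inequality. ∎
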